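\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
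\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title{A Short Proof of the Averaged Colmez Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The average of the Faltings heights attached to the CM types of a CM field is given by the logarithmic derivative of a quadratic L-function. This was conjectured by Colmez, and proved by Yuan--Zhang and by Andreatta--Goren--Howard--Madapusi Pera. Here we give a short proof, in which no intersection multiplicity at a finite place has to be computed.

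\subsection{Statements}

Let $A$ be an abelian scheme of relative dimension $g$ over the ring of integers of a number field $K$. At each embedding $\sigma:K\to\BC$, give the line bundle $\omega(A)=\det\Lie(A)^\vee$ the norm
$$\|\alpha\|_\sigma^2=\frac1{(2\pi)^g}\int_{A_\sigma(\BC)}|\alpha\wedge\bar\alpha|.$$
The Faltings height of $A$ is $h(A)=\deg\omega(A)$. Here and below, $\deg$ of a hermitian line bundle over $O_K$ means its arithmetic degree divided by $[K:\BQ]$.

Let $E$ be a CM field of degree $2g$ with maximal totally real subfield $F$. If $A$ has complex multiplication by $O_E$ of type $\Phi$, then $h(A)$ depends only on $\Phi$ (see \cite{Co}, or (\ref{sum over Phi}) below), and is denoted by $h(\Phi)$. Write $d_F$ and $d_E$ for the absolute values of the discriminants, and $d_{E/F}=d_E/d_F^2$. Write $\eta$ for the quadratic character of $E/F$, and $L_f(s,\eta)$ for its L-function without gamma factors.

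\begin{thm}\label{main}
For every CM field $E$,
$$\frac1{2^g}\sum_\Phi h(\Phi)=-\frac12\frac{L_f'(0,\eta)}{L_f(0,\eta)}-\frac14\log(d_{E/F}d_F),$$
the sum being over the $2^g$ CM types of $E$.
\end{thm}

\begin{remark}
The case $g=1$ is the Chowla--Selberg formula, which is reproved here and not assumed. Colmez \cite{Co} predicted the value of each $h(\Phi)$. His conjecture was proved for abelian fields in \cite{Co, Ob}, and for a class of quartic fields by Yang \cite{Ya}. Theorem \ref{main} is due to \cite{YZ} and \cite{AGHM}; the second proof is surveyed in \cite{Ho2}. Tsimerman \cite{Ts} deduced from it the Andr\'e--Oort conjecture for Siegel modular varieties.
\end{remark}

\begin{remark}
Both earlier proofs match supersingular intersection multiplicities with derivatives of local Whittaker functions, and both use integral $p$-adic Hodge theory to pass to Faltings heights. They also need a source of relations among special divisors: modularity of a generating series in \cite{YZ}, and Borcherds products on integral models in \cite{AGHM}. Recent work on unitary Shimura varieties, such as \cite{Gu}, follows the method of \cite{YZ}.

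None of these steps occurs below. The main new observation is that a quadratic base change lets us treat one prime $p$ at a time, \emph{assuming that $E/F$ is split above $p$}. The relevant CM points then do not meet in characteristic $p$. A second observation is that one relation among CM divisors is enough, and the Mordell--Weil theorem provides one.
\end{remark}

\begin{remark}
We take for granted the basic theory of abelian schemes (moduli, deformations, semistable reduction, Mordell--Weil), of regular models of curves, and of theta and Eisenstein series on $\SL_2$. Two more specific results are quoted: the Siegel--Weil formula for anisotropic binary forms, stated in (\ref{SW}), and the rational structure on Hilbert modular forms, stated as Theorem \ref{rationality}. No result of \cite{YZ}, \cite{AGHM} or \cite{Co} is used.
\end{remark}

\subsection{Faltings heights}

Part I (\S2--\S3) reduces Theorem \ref{main} to a congruence. For a CM type $\Phi$ and an embedding $\tau$ of $E$, we define a height $\gh(\Phi,\tau)$ from the $\tau$-part of the de Rham homology. If $\tau\in\Phi$, let $\Phi^\tau$ be the type in which $\tau$ is replaced by $\bar\tau$. Put
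$$\kappa(\Phi,\tau)=\gh(\Phi^\tau,\tau)-\gh(\Phi,\tau),\qquad
\kappa_E=-\frac1g\,\frac{L_f'(0,\eta)}{L_f(0,\eta)}.$$
The idea of decomposing $h(\Phi)$ and comparing such nearby types is taken from \cite[\S2]{YZ}; heights indexed by $(\Phi,\tau)$ go back to \cite{Co}. By a computation of discriminants (Proposition \ref{average}), Theorem \ref{main} follows from the next statement.

\begin{thm}\label{nearby}
For every CM field $E$, every CM type $\Phi$ and every $\tau\in\Phi$, we have $\kappa(\Phi,\tau)=\kappa_E$.
\end{thm}

For a prime $p$, let $\CR_p\subset\BR$ be the $\BQ$-span of the numbers $\log\ell$ for primes $\ell\ne p$. We write $\equiv$ for congruence modulo $\CR_p$. By unique factorization, $\bigcap_p\CR_p=0$. Thus an identity can be proved one prime at a time, a device also used in \cite{AGHM}. We say that $E$ is \emph{split above $p$} if all places of $F$ above $p$ split in $E$.

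\begin{thm}\label{split}
If $g\ge2$ and $E$ is split above $p$, then $\kappa(\Phi,\tau)\equiv\kappa_E$ for all $\Phi$ and all $\tau\in\Phi$.
\end{thm}

To deduce Theorem \ref{nearby}, take any $E$, and choose another CM extension $E'$ of $F$ which is split above $p$. Then $M=EE'$ is also split above $p$, and $\kappa_E=2\kappa_M-\kappa_{E'}$. We show in \S3 that the heights satisfy the same relation.

\subsection{Heights at a split prime}

Part II (\S4--\S6) proves Theorem \ref{split}.

\subsubsection*{A rational function}
The pair $(\Phi,\Phi^\tau)$ defines a unitary Shimura curve with good reduction above $p$. It carries infinitely many CM points with pairwise distinct reductions, at which the cotangent line has degree $\equiv\kappa(\Phi,\tau)$. Some nonzero divisor supported on these points is the divisor of a function $f$. The norms of the leading coefficients of $f$ then compute $\kappa(\Phi,\tau)$ modulo $\CR_p$.

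\subsubsection*{A form with two weights}
We integrate $\log|f|^2$ against the theta form of Kudla--Millson \cite{KM}, using Kudla's Green functions \cite{Ku} as in \cite{BF, KRY}. To this we add a mixed theta--Eisenstein series of the kind used in \cite{GZ, YZ}. After a sieve at $p$, the sum is a holomorphic form of weight two. Modulo $\CR_p$, it equals $\kappa(\Phi,\tau)-\kappa_E$ times a nonzero theta series of weight one, so this multiplier lies in $\CR_p$. Separation by weight is also the principle of \cite[Lemma 6.1]{YZ}. Modular forms with coefficients in a quotient of $\BR$ by logarithms of primes appear in the work of W.~Zhang \cite{Zh}.

\part{Faltings heights}

In this part we derive Theorems \ref{main} and \ref{nearby} from Theorem \ref{split}. Throughout the paper, $K\subset\bar\BQ\subset\BC$ is a sufficiently large number field. In particular, it contains the conjugates of $E$, and CM types are subsets of $\Hom(E,K)$. Polarizations are always assumed to induce complex conjugation on $E$.

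\section{Heights of eigenlines}

In this section, we define $\gh(\Phi,\tau)$ and express the average of $h(\Phi)$ through the differences $\kappa(\Phi,\tau)$.

\subsection{Hodge metrics}

Let $A$ be an abelian scheme of relative dimension $ng$ over an $O_K$-scheme $S$, with an action of $O_E$. Its de Rham homology $H=H(A)$ sits in an exact sequence
$$0\lra\Fil\lra H\lra\Lie(A)\lra0.$$
The module $H$ is locally free of rank $n$ over $O_E\otimes\CO_S$ (cf. \cite[\S1]{Ra}). Indeed, by Nakayama's lemma and a count of ranks, it is enough to see this at geometric points. There the Betti homology or the Dieudonn\'e module is torsion-free over a product of Dedekind rings, and it has constant rank because endomorphisms have rational characteristic polynomials. So for $\tau:E\to K$ we get a vector bundle of rank $n$,
$$H_\tau=H\otimes_{O_E\otimes\CO_S,\,\tau}\CO_S.$$

A polarization $\lambda$ gives an alternating pairing $(\ ,\ )_\lambda$ on $H$. Over $\BC$, it is $2\pi i$ times the Riemann form, up to sign. The \emph{Hodge metric} on $H_1(A,\BC)$ is the metric for which the two Hodge components are orthogonal and $\|x\|^2=|(x,\bar x)_\lambda|$ on each of them. The eigenspaces of $E$ are mutually orthogonal, and we metrize $H_\tau$ by identifying it with an eigenspace.

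For $A/O_K$ of CM type $(O_E,\Phi)$ and any $\tau:E\to K$, define
$$\gh(\Phi,\tau)=\deg H_\tau(A)+\frac1{4g}\log\deg\lambda.$$

We will often localize at $p$. Put $O=O_K\otimes\BZ_{(p)}$, a principal ideal domain. An invertible $O$-module with metrics at the archimedean places has a degree in $\BR/\CR_p$, namely $-[K:\BQ]^{-1}\sum_\sigma\log\|s\|_\sigma$ for any generator $s$. This agrees with $\deg$ for modules coming from $O_K$.

\begin{lem}\label{independence}
The number $\gh(\Phi,\tau)$ does not depend on $(A,\lambda)$.
\end{lem}

\begin{proof}
Any other polarization of $A$ is $\lambda a$ with $a\in F$ totally positive. The change multiplies the squared norm at $\sigma$ by $\sigma\tau(a)$, and $\deg\lambda$ by $\RN_{F/\BQ}(a)^2$. The two effects cancel. If $A'$ has the same type as $A$, then for each $p$ there is an $O_E$-isogeny $A'\to A$ of degree prime to $p$. Pulling back $\lambda$, we see that the two heights are congruent modulo $\CR_p$. As $p$ is arbitrary, they are equal.
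\end{proof}

\begin{lem}\label{induced}
Let $M$ be a CM field which is a quadratic extension of $E$. Let $\Phi_M$ be the type of $M$ induced by $\Phi$, and let $\tau$ be an embedding of $M$. Then $\gh(\Phi_M,\tau)-\gh(\Phi,\tau|_E)$ depends only on $M/E$.
\end{lem}

\begin{proof}
The abelian scheme $A_M=A\otimes_{O_E}O_M$ has type $\Phi_M$, and $H_\tau(A_M)=H_{\tau|_E}(A)$. Let $\lambda_M$ be the tensor product of $\lambda$ and the hermitian form $\tr_{M/E}(a\bar b)$ on $O_M$. At a complex place $\sigma$, write the Riemann form of $\lambda$ as $\tr_{E/\BQ}\,s(x,y)$ with $s$ skew-hermitian. That of $\lambda_M$ is $\tr_{M/\BQ}(a\bar b\,s(x,y))$. For both polarizations, the image of $x\in H_1(A_\sigma,\BQ)$ in $H_\tau$ has squared norm $2\pi|\sigma\tau s(x,x)|$. Finally, $\deg\lambda_M/(\deg\lambda)^2$ is the norm of the different of $M/E$.
\end{proof}

\subsection{The average over CM types}

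\begin{pro}\label{average}
We have
$$\frac1{2^g}\sum_\Phi h(\Phi)=\frac1{2^{g+1}}\sum_\Phi\sum_{\tau\in\Phi}\kappa(\Phi,\tau)-\frac14\log(d_{E/F}d_F).$$
In particular, Theorem \ref{nearby} implies Theorem \ref{main}.
\end{pro}

\begin{proof}
For $\Sigma\subset\Hom(E,K)$, let $D(\Sigma)$ be $[K:\BQ]^{-1}$ times the logarithm of the order of the cokernel of $O_E\otimes O_K\to O_K^\Sigma$. For $\tau\ne\tau'$, let $\gd(\tau,\tau')$ be the ideal of $O_K$ generated by all $\tau(a)-\tau'(a)$ with $a\in O_E$. Then
$$D(\Sigma)=\frac1{[K:\BQ]}\sum_{\{\tau,\tau'\}\subset\Sigma}\log\RN\gd(\tau,\tau').$$
To see this, complete at a place of $K$ above a prime $\ell$. Embeddings inducing different places of $E$ are separated by idempotents. For those inducing a given place $\nu$, the ring $O_{E,\nu}$ is generated over $\BZ_\ell$ by one element, and the formula is the Vandermonde determinant.

For $\Sigma=\Hom(E,K)$ we have $D(\Sigma)=\frac12\log d_E$. Since $\gd(\tau,\bar\tau)$ is generated by the different of $E/F$, the $g$ conjugate pairs contribute $\frac12\log d_{E/F}$. The other pairs therefore contribute $\log d_F$, and each of them lies in a quarter of the CM types. Hence
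\begin{equation}\label{average D}
\frac1{2^g}\sum_\Phi D(\Phi)=\frac14\log d_F.
\end{equation}

Let $(A,\lambda)$ have type $\Phi$, and give $H$ and $\Lie(A)$ the Hodge metrics. The determinant of $(\ ,\ )_\lambda$ is an isometry from $(\det H)^{\otimes2}$ onto $(\deg\lambda)O_K$, so
$$\deg\det H=-\tfrac12\log\deg\lambda.$$
At a complex place, take orthonormal coordinates $z_j$ on $\Lie(A)$. The Riemann form is then the $2$-form $\pm\frac i{2\pi}\sum dz_j\wedge d\bar z_j$, whose $g$-th power has integral $\pm g!\sqrt{\deg\lambda}$. So $dz_1\wedge\dots\wedge dz_g$ has squared Faltings norm $\sqrt{\deg\lambda}$, and
$$\deg\det\Lie(A)=-h(A)-\tfrac14\log\deg\lambda.$$

As $H$ is an invertible $O_E\otimes O_K$-module, the cokernel of $H\to\bigoplus_{\tau\in\Sigma}H_\tau$ is measured by $D(\Sigma)$. The image is $\Lie(A)$ for $\Sigma=\Phi$, and is $H$ for $\Sigma=\Hom(E,K)$. This gives
\begin{equation}\label{sum over Phi}
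\sum_{\tau\in\Phi}\gh(\Phi,\tau)=-h(A)+D(\Phi),\qquad
\sum_{\tau:E\to K}\gh(\Phi,\tau)=\frac12\log d_E.
\end{equation}
Therefore
$$2h(\Phi)=\sum_{\tau\notin\Phi}\gh(\Phi,\tau)-\sum_{\tau\in\Phi}\gh(\Phi,\tau)+2D(\Phi)-\frac12\log d_E.$$
Now average over $\Phi$ and use (\ref{average D}). The pairs $(\Phi',\tau)$ with $\tau\notin\Phi'$ are exactly the pairs $(\Phi^\tau,\tau)$ with $\tau\in\Phi$, so the result follows.
\end{proof}

\section{Reduction to split primes}

In this section, we attach a moduli space to a pair of CM types. When it is a surface, it gives a linear relation among the heights $\gh(\Phi,\tau)$, and this relation reduces Theorem \ref{nearby} to Theorem \ref{split}. The case of a curve is used in Part II.

\subsection{Unitary Shimura varieties}\label{moduli}

Assume that $E$ is split above $p$. Let $\Phi_0\neq\Phi_1$ be CM types with $\Phi_0\cap\Phi_1\ne\emptyset$. Choose $A_i/O_K$ of type $(O_E,\Phi_i)$, with polarizations $\lambda_i$ of degree prime to $p$. Such $\lambda_i$ exist: the kernel of any polarization is $A_i[\mathfrak c]$ for an ideal $\mathfrak c=\bar{\mathfrak c}$, which is generated at $p$ by a totally positive element of $F$, and we may rescale by that element.

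Write $\wh V$ for the adelic Tate module. For a polarized $A$ with an action of $E$, the module $\Hom_E(\wh VA_0,\wh VA)$ has the hermitian form $\pair{x,y}=y^\dagger x\in\BA_{E,f}$, where $\dagger$ is the adjoint for the polarizations. Put
$$\BV=\Hom_E(\wh VA_0,\wh V(A_0\times A_1))=\BA_{E,f}\,e\oplus\BW.$$
Here $e$ is the inclusion of $A_0$, and $\BW=\Hom_E(\wh VA_0,\wh VA_1)$. The integral Tate modules define a lattice $\Lambda\subset\BV$, which is self-dual at $p$. Let $\BG$ be the unitary group of $\BV$, and let $\BT=\BA_{E,f}^1\times\BA_{E,f}^1$ be the subgroup preserving both summands. The superscript $1$ denotes elements of relative norm one. Fix $N\ge3$ prime to $p$, and let $U=U_pU^p\subset\BG$ consist of the elements preserving $\Lambda$ and acting trivially on $\Lambda/N\Lambda$.

For an $O$-scheme $S$, let $\CM(S)$ be the set of isomorphism classes of triples $(A,\lambda,\alpha)$, where
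\begin{enumerate}[(1)]
\item $A/S$ is an abelian scheme of relative dimension $2g$, up to isogeny of degree prime to $p$, with an action of $O_E\otimes\BZ_{(p)}$;
\item $\lambda$ is a quasi-polarization which is an isomorphism in this isogeny category;
\item $\alpha$ is a $U^p$-orbit of isometries $\BV^p\to\Hom_E(\wh V^pA_0,\wh V^pA)$, invariant under the fundamental group.
\end{enumerate}
Isomorphisms preserve $\lambda$ exactly. If $A$ is normalized by the lattice $\alpha(\Lambda^p)$, then $\lambda$ is a polarization of fixed degree, and $\alpha$ gives a full level $N$ structure. Thus $\CM$ is a quasi-projective $O$-scheme by the usual argument; see \cite[\S5]{Ko}. This form of the moduli problem, with an auxiliary $A_0$, is that of \cite[\S3--\S4]{RSZ}.

Let $X\subset\CM_K$ be the open and closed locus where $\Lie(A)$ has type $\Phi_0+\Phi_1$. Let $\CX$ be its closure in $\CM$.

\begin{lem}\label{proper}
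The scheme $\CX$ is projective over $O$.
\end{lem}

\begin{proof}
By the valuative criterion, it is enough to show that a point $A$ of $X$ over a complete discretely valued field has potentially good reduction. We may assume that the reduction is semi-abelian. Its toric part lifts to a formal subtorus, with cocharacter group $Y$ say. If $Y\ne0$, then $Y_\BQ$ is a nonzero $E$-vector space, so every embedding of $E$ occurs in $\Lie(A)$. But the conjugates of the elements of $\Phi_0\cap\Phi_1$ do not occur.
\end{proof}

\subsubsection*{Complex uniformization}

Extend each $\sigma:K\to\BC$ to $\bar\BQ$. Betti homology gives a hermitian plane
$$V_\sigma=\Hom_E\big(H_1(A_{0,\sigma},\BQ),H_1((A_0\times A_1)_\sigma,\BQ)\big)=Ee\oplus W_\sigma$$
with $V_\sigma\otimes_E\BA_{E,f}=\BV$. The line $W_\sigma$ is negative at the real places $v$ of $F$ where $\sigma\Phi_0$ and $\sigma\Phi_1$ differ, and positive at the others. Let $\BD_\sigma$ be the product, over the former places, of the discs of negative lines in $V_{\sigma,v}$. Then
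\begin{equation}\label{uniformization}
X_\sigma(\BC)=\mathrm U(V_\sigma)\bs\BD_\sigma\times\BG/U.
\end{equation}
The abelian variety at $[l,k]$ has rational homology $H_1(A_{0,\sigma},\BQ)\otimes_EV_\sigma$. Its complex structure is that of $A_{0,\sigma}$, reversed along $l$. Its lattice is given by $k\Lambda$, and its level structure by $k$.

Every point $A$ has this form. Indeed, $\Hom_E(H_1(A_{0,\sigma},\BQ),H_1(A,\BQ))$ is isometric to $V_\sigma$ at infinity by the Lie type, at the finite places away from $p$ by $\alpha$, and at $p$ because $E$ is split there. So the Hasse principle applies. Moreover, the self-dual lattices in $\BV_p$ form one orbit under $\BG_p$. The action in (\ref{uniformization}) is free since $N\ge3$.

\subsection{A linear relation}

The next result is a case of the linearity of heights established in \cite{Co}. We prove it directly by the deformation argument of Gross \cite{Gr}. Another integral version of that argument is in \cite[\S5.3]{BHKRY}.

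\begin{pro}\label{linear}
Assume that $g\ge3$ and that $E$ is split above $p$. Fix embeddings $\tau$ and $\rho$ of $E$, possibly equal. Then the class of $\gh(\Phi^\rho,\tau)-\gh(\Phi,\tau)$ in $\BR/\CR_p$ is the same for all CM types $\Phi$ containing $\rho$.
\end{pro}

\begin{proof}
It suffices to show, for distinct $\rho,\rho'\in\Phi$, that
\begin{equation}\label{square}
\gh(\Phi,\tau)+\gh((\Phi^{\rho})^{\rho'},\tau)\equiv\gh(\Phi^\rho,\tau)+\gh(\Phi^{\rho'},\tau).
\end{equation}
Apply \S\ref{moduli} to $\Phi_0=\Phi$ and $\Phi_1=(\Phi^\rho)^{\rho'}$; these types meet because $g\ge3$. Then $X$ is a smooth projective surface. Consider the metrized line bundle $\CL=\det H_\tau$ on $\CX$. Its degree at the point $P=A_0\times A_1$ is the left side of (\ref{square}).

Let $\sigma$ be the inclusion of $K$ in $\BC$. By weak approximation, choose $e'\in V_\sigma$ close to $e$ at $p$, negative at $\rho|_F$, and positive at $\rho'|_F$. The decomposition $V_\sigma=Ee'\oplus e'^\perp$ splits $\Lambda_p$, and it determines a point $l'\in\BD_\sigma$. The point $P'=[l',1]$ lies on the same geometric component as $P$. Up to isogeny of degree prime to $p$, it is a polarized product of CM abelian varieties of types $\Phi^\rho$ and $\Phi^{\rho'}$. So $P'$ is algebraic, and the degree of $\CL$ at $P'$ is the right side of (\ref{square}).

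After enlarging $K$, join $P$ and $P'$ by a map $C\to X$, where $C$ is a smooth, projective, geometrically connected curve. Extend it to $\CC\to\CX$ for a regular projective model $\CC$ over $O$. We will show that a power of $\CL$ has a generator on $\CC$ whose norm is constant on each $C_\sigma(\BC)$. This implies (\ref{square}).

On $C_\sigma(\BC)$, the Gauss--Manin connection on $\CL$ preserves the metric, because $\|x_1\wedge x_2\|^2=|\det((x_i,\bar x_j)_\lambda)|$. Its monodromy is given by determinants of elements of a group $\mathrm U(V_\sigma)\cap kUk^{-1}$. These are units in $E^1$, hence roots of unity. So a power $\CL^{\otimes n}$ is trivial on $C$, and any generator $s$ on $C$ has constant norm on each $C_\sigma(\BC)$.

Next, $\CL$ has degree zero on every smooth projective curve $Y\to\CX$ over $\bar\BF_p$. Indeed, on $Y$ write $H=\bigoplus_\chi H^\chi$ as the sum of the generalized eigenspaces for the homomorphisms $\chi:O_E\to\bar\BF_p$. Frobenius and Verschiebung give $O_E$-linear maps between $H$ and $H^{(p)}$, and the kernel of each is the image of the other. Hence
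$$\deg H^{\chi^p}=\deg\,(H^{(p)})^{\chi^p}=p\deg H^\chi.$$
By iteration, all these degrees vanish. If $\chi$ is the reduction of $\tau$, then $H^\chi$ is an iterated extension of copies of $H_\tau$. So $\deg_Y\CL=0$.

The divisor of $s$ on $\CC$ is thus vertical, and has degree zero on every vertical curve. By Zariski's lemma \cite[\S9.1]{Li}, it is a rational combination of whole fibers. These are principal, so a constant multiple of a power of $s$ is the required generator.
\end{proof}

\subsection{Proof of Theorem \ref{nearby}}

Assume Theorem \ref{split}. Let $E$ and $E'$ be distinct CM extensions of $F$, and put $M=EE'$. The quadratic L-function of the CM field $M$ is the product of those of $E$ and $E'$. Hence
\begin{equation}\label{L relation}
\kappa_E+\kappa_{E'}=2\kappa_M.
\end{equation}
Let $\tau$ be an embedding of $M$, and let $\rho$ be the other extension of $\tau|_E$. Then $\bar\rho$ is the other extension of $\tau|_{E'}$. For types $\Phi\ni\tau|_E$ and $\Phi'\ni\tau|_{E'}$, Lemma \ref{induced} gives
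\begin{equation}\label{two flips}
\begin{aligned}
\kappa(\Phi,\tau|_E)&=\gh((\Phi_M^\tau)^\rho,\tau)-\gh(\Phi_M,\tau),\\
\kappa(\Phi',\tau|_{E'})&=\gh((\Phi_M'^{\,\tau})^{\bar\rho},\tau)-\gh(\Phi'_M,\tau).
\end{aligned}
\end{equation}

Suppose first that $g\ge2$. Given $E$ and $p$, choose $E'\ne E$ split above $p$, by weak approximation. Then $M$ is split above $p$ as well. Apply Proposition \ref{linear} to $M$ and $\tau$, and write $\Delta(\rho_1)\in\BR/\CR_p$ for the class attached to an embedding $\rho_1$. By definition, $\Delta(\bar\rho)=-\Delta(\rho)$. So (\ref{two flips}) reads
$$\kappa(\Phi,\tau|_E)\equiv\Delta(\tau)+\Delta(\rho),\qquad
\kappa(\Phi',\tau|_{E'})\equiv\Delta(\tau)-\Delta(\rho).$$
Theorem \ref{split}, for $M$ and for $E'$, gives $\Delta(\tau)\equiv\kappa_M$ and $\kappa(\Phi',\tau|_{E'})\equiv\kappa_{E'}$. Therefore
$$\kappa(\Phi,\tau|_E)\equiv2\kappa_M-\kappa_{E'}=\kappa_E.$$
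This holds for every $p$, so it is an equality.

Now let $g=1$, so that $\Phi_M=\{\tau,\rho\}$ and $\Phi'_M=\{\tau,\bar\rho\}$. The sum of the two lines of (\ref{two flips}) is $\kappa(\Phi_M,\tau)+\kappa(\Phi'_M,\tau)$, which equals $2\kappa_M$ by the case just proved. By (\ref{L relation}), the errors $\kappa(\Phi,\tau|_E)-\kappa_E$ of any two distinct imaginary quadratic fields have sum zero, for any choice of their embeddings. Using three fields, we see that each error is zero. \qed

\part{Heights at a split prime}

In this part we prove Theorem \ref{split}. So $g\ge2$, the field $E$ is split above $p$, and $\tau\in\Phi$. We use the notation of \S\ref{moduli} with $\Phi_0=\Phi$ and $\Phi_1=\Phi^\tau$, and we write $\kappa=\kappa(\Phi,\tau)$.

Now $X$ is a curve, and $W_\sigma$ is negative only at the place $v(\sigma)=\sigma\tau|_F$. Each real place of $F$ equals $v(\sigma)$ for exactly $[K:\BQ]/g$ embeddings $\sigma$.

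Fix a totally positive $\xi\in F$ which generates the inverse different of $F$ at all places above $p$. On our hermitian spaces, put $Q(x)=\xi\pair{x,x}$. Call $m\in F$ \emph{admissible} if $m/\xi$ is a unit at all places above $p$. Since $p\nmid d_{E/F}$, every admissible $m$ satisfies
\begin{equation}\label{admissible}
\log|\RN m|+\log(d_Fd_{E/F})\equiv0.
\end{equation}

\section{The Shimura curve}

In this section, we show that $\CX$ is smooth and that certain CM points stay apart modulo $p$. We then express $\kappa$ through the values of a rational function on special divisors.

\subsection{Good reduction}

\begin{pro}\label{smooth}
The scheme $\CX$ is smooth over $O$. The $\tau$-part of $\Fil$ on $X$ extends to a line subbundle $\CF\subset H_\tau$ on $\CX$, and the Kodaira--Spencer map gives an isomorphism
$$\Omega_{\CX/O}\simeq\CF\otimes(H_\tau/\CF)^{-1}.$$
\end{pro}

\begin{proof}
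We cut out $\CX$ by an annihilator condition on the Lie algebra, in the manner of \cite{Ho1} and of the Eisenstein condition in \cite{RSZ}. Put $R=O_E\otimes O$ and $\Psi=\Phi\setminus\{\tau\}$, and define
$$J=\ker(R\to O^\Psi),\qquad J'=\ker(R\to O^{\Psi\cup\{\tau,\bar\tau\}}).$$
These are $O$-direct summands of $R$, of ranks $g+1$ and $g-1$. Since $E$ is split above $p$, the map $(\tau,\bar\tau):R\to O\times O$ is surjective. It embeds $J/J'$ as an ideal of rank two, so $J/J'\simeq O\times O$ as an $R$-module. On $\CM$ we obtain
$$JH/J'H\simeq H_\tau\oplus H_{\bar\tau}.$$

The pairing on $H$ is perfect, and $\bar JJ'=0$. Comparing ranks gives $JH=(J'H)^\perp$. So the pairing descends to a perfect pairing on $H_\tau\oplus H_{\bar\tau}$, for which both summands are isotropic. Consequently, $O_E$-stable Lagrangian subbundles of $H$ containing $J'H$ correspond bijectively to subbundles $\CF\subset H_\tau$. The Lagrangian attached to $\CF$ is the inverse image in $JH$ of $\CF\oplus\CF^\perp$, where $\CF^\perp\subset H_{\bar\tau}$.

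Let $\CX'\subset\CM$ be the closed subscheme on which $\Fil\supset J'H$ and the corresponding $\CF$ has rank one. Its generic fiber is $X$. By Serre--Tate and Grothendieck--Messing \cite[Ch.~V]{Me}, the lifts of a point of $\CM$ across a square-zero thickening of Artin rings correspond to the $O_E$-stable Lagrangian lifts of $\Fil$. The lifts lying in $\CX'$ thus correspond to the lifts of the line $\CF$ in a free module of rank two. So $\CX'$ is smooth, with tangent bundle $\Hom(\CF,H_\tau/\CF)$. Being flat, it equals $\CX$.
\end{proof}

We give $\Omega_{\CX/O}$ the metric induced by this isomorphism. Over $\BC$, the Kodaira--Spencer map is the derivative of the period map, and $\CF$ corresponds to the negative line $l\subset V_{\sigma,v}$, where $v=v(\sigma)$. This has the following concrete meaning. Choose coordinates on $V_{\sigma,v}$ with $Q=|x_0|^2-|x_1|^2$, and parametrize $\BD_\sigma$ by $l=\BC\cdot(w,1)$ with $|w|<1$. Then
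\begin{equation}\label{disc metric}
\|dw\|=1\quad\text{at }w=0.
\end{equation}

Call a point $(A,\lambda,\alpha)\in X(\bar\BQ)$ \emph{good} if $A$ is isomorphic to $A_0\times A_1$, with its $O_E$-action, up to isogeny of degree prime to $p$.

\begin{lem}\label{good points}
\begin{enumerate}[(1)]
\item The degree of $\Omega_{\CX/O}$ at any good point is $\equiv\kappa$.
\item Distinct good points have distinct reductions at every place of $\bar\BQ$ above $p$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\End^0_E(A_0\times A_1)=E\times E$, so the polarization of a good point is a product. Both factors have degree prime to $p$. Thus $H_\tau=H_\tau(A_0)\oplus H_\tau(A_1)$ is an orthogonal sum. Also $\CF=H_\tau(A_1)$, since this holds generically and both are subbundles. So the degree is $\equiv\gh(\Phi_1,\tau)-\gh(\Phi_0,\tau)$, which proves (1).

For (2), let $\bar A_i$ be the reduction of $A_i$. Then $\End^0_E(\bar A_i)=E$, because the $\ell$-adic Tate module has rank one over $E\otimes\BQ_\ell$. A nonzero $E$-linear map between $\bar A_0$ and $\bar A_1$ would be an isogeny, because a nonzero abelian variety with an action of $E$ has dimension at least $g$. Let $\nu$ be the $p$-adic place of $E$ induced by $\tau$. The dimension of $\bar A_i[\nu^\infty]$ is the number of elements of $\Phi_i$ inducing $\nu$. Since $\bar\tau$ induces $\bar\nu\ne\nu$, the two dimensions differ by one. Hence there is no such isogeny.

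An isomorphism between the reductions of two good points is therefore given by a pair of units of $O_E\otimes\BZ_{(p)}$, and so lifts to characteristic zero. The lift respects $\lambda$ and $\alpha$, since reduction is injective on homomorphisms and bijective on Tate modules away from $p$.
\end{proof}

\subsection{A principal CM divisor}

For $k\in\BG$, let $P_k\in X(\bar\BQ)$ be the point obtained from $(A_0\times A_1,\lambda_0\times\lambda_1)$ by taking the lattice $k\Lambda$ and the level structure $k$. For every $\sigma$, this is the point $[l_0,k]$ of (\ref{uniformization}), where $l_0=W_{\sigma,v(\sigma)}$. Put $T=E^1\times E^1$. Then $P_k=P_{k'}$ if and only if $k'\in TkU$. If $k\in\BT\BG^pU$, then $k_p\Lambda_p$ is the sum of self-dual lattices in the two summands of $\BV_p$, so $P_k$ is good.

The group $\Gal(\bar\BQ/K)$ acts on $\BV$ by isometries preserving both summands, that is, through $\BT$. As $T\bs\BT$ is compact, each $k\in\BG^p$ gives a divisor
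$$C(k)=\sum_{k'\in T\bs\BT kU/U}P_{k'}$$
defined over $K$. Distinct double cosets $\BT kU$ give disjoint divisors. There are infinitely many of them: at a split place $u\nmid p$, the group $\GL_2(F_u)$ is not compact modulo its diagonal torus.

By the Mordell--Weil theorem, $\Pic(X)$ is finitely generated. So there is a rational function $f$ on $X$, nonzero on each component, with
$$D:=\mathrm{div}(f)=n_1C(k_1)+\dots+n_rC(k_r),\qquad n_1\ne0,$$
where the $k_i\in\BG^p$ lie in distinct double cosets. The Stein factorization of $\CX\to\mathrm{Spec}\,O$ has smooth connected fibers over a product of principal ideal domains. After scaling $f$ on each component of $X$, we may thus assume that \emph{the divisor of $f$ on $\CX$ has no vertical part}.

We also write $D=\sum_kn(k)P_k$. Here and below, $k$ runs over $T\bs\BG/U$. The function $n$ has finite support and is invariant under $\BT$.

\subsection{Special divisors}

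Let $\varphi=\varphi^p\otimes1_{\Lambda_p}$, where $\varphi^p$ is the characteristic function of a $U^p$-stable compact open subset of $\BV^p$. For admissible $m$, define a divisor $Z(m)$ on $X$ by giving the point $(A,\lambda,\alpha)$ the multiplicity
$$\sum_{x\in\Hom_{O_E}(A_0,A)\otimes\BZ_{(p)},\ Q(x)=m}\varphi^p(\alpha^{-1}x).$$
In terms of (\ref{uniformization}), the multiplicity of $[l,k]$ is the sum of $\varphi(k^{-1}x)$ over $x\in V_\sigma$ with $Q(x)=m$ and $x\perp l$. The support is discrete, hence finite. The first description shows that $Z(m)$ is defined over $K$. It is zero unless $m$ is totally positive.

Every point of $Z(m)$ is good. Indeed, $x^\dagger x=m/\xi$ is a unit at $p$, so $x$ makes $A_0$ a direct factor of $A$ up to isogeny of degree prime to $p$, and the complement has type $\Phi_1$.

For any $m\in F$, define the integer
\begin{equation}\label{b}
b(m)=\sum_kn(k)\sum_{x\in Ee,\ Q(x)=m}\varphi(k^{-1}x).
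\end{equation}
If $m$ is admissible, then $b(m)=\sum_P\ord_P(D)\,\ord_P(Z(m))$.

\begin{lem}\label{nonzero}
One can choose $\varphi^p$ so that $b(\xi)\ne0$.
\end{lem}

\begin{proof}
The sets $Y_i=U^pk_i^{-1}\BT^pe$ are closed in $\BV^p$, since $\BT^pe$ is closed and $U^p$ is compact. They are disjoint, since the stabilizer of $e$ in $\BG^p$ lies in $\BT^p$. Take a $U^p$-stable compact open neighborhood of $k_1^{-1}e$ which misses $Y_2,\dots,Y_r$. Then only $k\in\BT k_1U$ can contribute to $b(\xi)$. All contributions have the sign of $n_1$, and that of $(k,x)=(k_1,e)$ is nonzero.
\end{proof}

We fix such a $\varphi$ from now on.

Let $u$ be a function on $X_\sigma(\BC)$ with logarithmic singularities. At a point $P$, choose a local coordinate $w$ vanishing at $P$ with $\|dw\|(P)=1$, and the constant $c$ for which $u-c\log|w|$ is smooth. Define the \emph{regularized value} $u^*(P)=(u-c\log|w|)(P)$. It does not depend on $w$. We extend $u^*$ additively to divisors.

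\begin{pro}\label{arithmetic side}
For every admissible $m$,
$$\frac1{[K:\BQ]}\sum_\sigma(\log|f_\sigma|)^*(Z(m))\equiv-b(m)\,\kappa.$$
\end{pro}

\begin{proof}
The statement is unchanged by enlarging $K$, so assume that all points of $D$ and $Z(m)$ are rational. By Lemma \ref{good points}(2), they extend to pairwise disjoint sections of $\CX$. Let $P$ be one of them, let $w$ be an equation of its section, and put $n=\ord_Pf$. Since $\mathrm{div}(f)$ has no vertical part, $f/w^n$ is a unit along the section. So $s=(f/w^n)(P)\,(dw)^{\otimes n}$ generates $P^*\Omega_{\CX/O}^{\otimes n}$, and $\log\|s\|_\sigma=(\log|f_\sigma|)^*(P)$. By Lemma \ref{good points}(1), the average of these numbers is $\equiv-n\kappa$. Now sum over $Z(m)$.
\end{proof}

\section{Eisenstein series}

In this section, we find the Fourier expansion, modulo $\CR_p$, of the central derivative of an incoherent Eisenstein series. This series is well known; see \cite{GZ, Ku, BKY}. We need only the rationality of its local factors, not their values.

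\subsection{Statement}

Write $z=(z_v)\in\CH^g$ for a point of the product of upper half planes indexed by the real places of $F$. Put $y=\mathrm{Im}\,z$ and $q^a=e^{2\pi i\tr(az)}$. A \emph{form of weight $j$} is a smooth function $G$ on $\CH^g$ such that $G(\gamma z)=\RN(cz+d)^jG(z)$ for all $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)$ in some congruence subgroup of $\SL_2(F)$. Its $m$-th coefficient is the function of $y$ multiplying $q^m$ in its Fourier expansion.

Let $\gamma_0$ be Euler's constant, and put $\beta(t)=\int_t^\infty e^{-u}\,du/u$. The function $\beta(t)+\log t+\gamma_0$ is entire and vanishes at $t=0$. Put
$$C(y)=\sum_v(\gamma_0+\log4\pi y_v)-\log(d_Fd_{E/F})+2g\kappa_E.$$
For a Schwartz function $\phi$ on $\BW$, a real place $v=v(\sigma)$, and $a\in F$, put
$$r_v(a,\phi)=\int_{E^1\bs\BA_{E,f}^1}\ \sum_{x\in W_\sigma,\ Q(x)=a}\phi(t^{-1}x)\,dt,$$
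where $dt$ has total mass one. This is a finite average. It depends on $\sigma$ only through $v$, by (\ref{SW}) below. For $a\neq0$, it vanishes unless $a$ is negative at $v$ and positive at the other real places.

\begin{pro}\label{Eisenstein}
Let $\phi=\phi^p\otimes\phi_p$ be a $\BQ$-valued Schwartz function on $\BW$, with $\phi_p$ the characteristic function of a self-dual lattice. There is a form $\CE(\phi)$ of weight one, linear in $\phi$, such that
$$\CE(\phi)=\phi(0)C(y)+\sum_{a=0\ \mathrm{or}\ a\gg0}c(a,\phi)q^a-\sum_v\sum_{a\ne0}r_v(a,\phi)\,\beta(4\pi|a_v|y_v)\,q^a$$
with constants $c(a,\phi)\in\CR_p$.
\end{pro}

\subsection{Proof of Proposition \ref{Eisenstein}}

We may assume that $\phi=\bigotimes_u\phi_u$ with $\BQ$-valued factors. Write $L(s)=L_f(s,\eta)$. Use the standard additive character $\psi$ of $F\bs\BA_F$, self-dual measures, and the Weil representation $\omega$ of $\SL_2(\BA_{F,f})$ attached to $(\BW,Q)$. For $\gamma$ with bottom row $(c,d)$, put
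$$\mathsf F_s(\gamma)=(\omega(\gamma)\phi)(0)\prod_{u\nmid\infty}\max(|c|_u,|d|_u)^{-s}.$$
Let $B$ be the upper triangular subgroup of $\SL_2$, and define
$$E(z,s)=\sum_{\gamma\in B(F)\bs\SL_2(F)}\mathsf F_s(\gamma)\,\frac{(\RN y)^{s/2}}{\RN(cz+d)\,|\RN(cz+d)|^s}.$$
This is a form of weight one, whose analytic continuation is holomorphic at $s=0$. We take $\CE(\phi)=E'(z,0)$.

Let $E^v(z,s)$ be the series obtained by replacing $cz_v+d$ by its complex conjugate. It is the Eisenstein series of the anisotropic binary space $W_\sigma$, for $v(\sigma)=v$. The Siegel--Weil formula (\cite{KR}; see also \cite[\S2.1]{YZZ}) says that its value at $s=0$ is twice the average of the theta series:
\begin{equation}\label{SW}
E^v(z,0)=2\sum_{a\in F}r_v(a,\phi)\,e^{-4\pi|a_v|y_v}q^a.
\end{equation}

By Poisson summation,
$$E(z,s)=\phi(0)(\RN y)^{s/2}+\sum_{a\in F}\Wh_a(s)\prod_vj(a_v,y_v,s)\cdot q^a,$$
where
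$$\Wh_a(s)=\int_{\BA_{F,f}}\mathsf F_s\begin{pmatrix}0&-1\\1&b\end{pmatrix}\psi(-ab)\,db,\qquad
j(a,y,s)=\int_\BR\frac{y^{s/2}e^{-2\pi ia(t+iy)}}{(t+iy)|t+iy|^s}\,dt.$$
The same expansion holds for $E^v$, with $t-iy$ in the denominator at $v$.

\subsubsection*{Archimedean factors}

Expressing the powers of $t\pm iy$ as gamma integrals gives
$$j(a,y,s)=\frac{-i(2\pi)^{1+s}y^{s/2}}{\Gamma(1+s/2)\Gamma(s/2)}\int_{\max(0,-a)}^\infty(t+a)^{s/2}t^{s/2-1}e^{-4\pi yt}\,dt.$$
Put $\Gamma_\BR(s)=\pi^{-s/2}\Gamma(s/2)$. Then
\begin{align*}
&j(a,y,0)=-2\pi i&&\text{for }a>0,\\
&j(a,y,0)=0,\quad j'(a,y,0)=-\pi i\,\beta(4\pi|a|y)&&\text{for }a<0,\\
&j(0,y,s)=-i\,y^{-s/2}\,\Gamma_\BR(s+1)/\Gamma_\BR(s+2).
\end{align*}
By complex conjugation, the factor of $E^v(z,0)$ at $v$ is $2\pi i\,e^{-4\pi|a|y}$ for $a<0$, and is $\pi i$ for $a=0$. So (\ref{SW}) gives
\begin{equation}\label{SW coefficients}
(-\pi i)^g\,\Wh_0(0)=-\phi(0),\qquad(-2\pi i)^g\,\Wh_a(0)=-2r_v(a,\phi),
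\end{equation}
where in the second identity $a$ is negative exactly at $v$.

\subsubsection*{Non-archimedean factors}

Let $u$ be a finite place of $F$, with prime ideal $\mathfrak p$, norm $N_u$, and local different $\gd_u$. The factor of $\Wh_a(s)$ at $u$ is
$$\Wh_{a,u}(s)=\int_{F_u}\max(1,|b|)^{-s}G_u(b)\psi(-ab)\,db,\qquad
G_u(b)=\gamma_u\int_{\BW_u}\phi_u(x)\psi(bQ(x))\,dx,$$
where $\gamma_u$ is a Weil index. Thus $\Wh_{a,u}(s)=\sum_{n\ge0}(\epsilon_n-\epsilon_{n-1})N_u^{-ns}$, with $\epsilon_{-1}=0$ and
$$\epsilon_n=\int_{\mathfrak p^{-n}}G_u(b)\psi(-ab)\,db
=\gamma_u\,\mathrm{vol}(\mathfrak p^{-n})\int_{Q(x)-a\,\in\,\mathfrak p^n\gd_u^{-1}}\phi_u(x)\,dx.$$
Every $\epsilon_n$ is a rational multiple of $c_u=\gamma_u\,\mathrm{vol}(O_{F,u})\,\mathrm{vol}(\Lambda_u\cap\BW_u)$, and $c_u=1$ for almost all $u$.

For large $|b|$ we have $G_u(b)=\eta_u(b)|b|^{-1}\phi_u(0)$, because
$$\begin{pmatrix}0&-1\\1&b\end{pmatrix}=\begin{pmatrix}b^{-1}&-1\\0&b\end{pmatrix}\begin{pmatrix}1&0\\b^{-1}&1\end{pmatrix}.$$
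So the sequence $\epsilon_n-\epsilon_{n-1}$ is eventually zero, unless $a=0$ and $\eta_u$ is unramified. In that case it is eventually geometric with ratio $\eta_u(\mathfrak p)$. Hence $\Wh_{a,u}(s)$ for $a\ne0$, and $\Wh_{0,u}(s)/L(s,\eta_u)$, belong to $c_u\BQ[N_u^{-s}]$. Moreover, if $a\notin Q(\BW_u)$, then $\epsilon_n=0$ for large $n$, and so $\Wh_{a,u}(0)=0$.

For almost all $u$, we have $G_u(b)=1$ if $|b|\le1$, and $G_u(b)=\eta_u(b)|b|^{-1}$ otherwise. This also holds for all $u\mid p$, where $\phi_u$ is the characteristic function of $O_{F,u}^2$ with $Q=\xi x_1x_2$. At these places,
$$\Wh_{0,u}(s)=\mathrm{vol}(O_{F,u})\,L(s,\eta_u)/L(s+1,\eta_u).$$
Likewise, for $a\ne0$ we have $\Wh_{a,u}(s)=L(s+1,\eta_u)^{-1}$ for almost all $u$. Put $c_f=\prod_uc_u$, which does not depend on $a$ or $\phi$. We conclude that
\begin{equation}\label{product}
\Wh_a(s)=\frac{c_fP_a(s)}{L(s+1)}\quad(a\ne0),\qquad\Wh_0(s)=\frac{c_fP_0(s)L(s)}{L(s+1)}.
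\end{equation}
Here $P_a(s)$ is a product, over finitely many $u$, of elements of $\BQ(N_u^{-s})$ which are regular at $s=0$. The factors of $P_0$ at $u\mid p$ are constant. Applying (\ref{SW coefficients}) to one pair $(a,\phi)$ with $a\neq0$ and $r_v(a,\phi)\ne0$, we also find
\begin{equation}\label{rational constant}
(2\pi i)^gc_f/L(1)\in\BQ.
\end{equation}

\subsubsection*{The coefficients}

If $a$ is negative at two or more places, the $a$-th term of $E(z,s)$ vanishes to second order at $s=0$. If $a$ is negative exactly at $v$, its derivative is $-r_v(a,\phi)\beta(4\pi|a_v|y_v)q^a$, by (\ref{SW coefficients}).

Let $a\gg0$. The line $W_\sigma$ fails to represent $a$ at exactly one real place. By Hilbert reciprocity, it also fails to do so at some finite place $u$. This place is not split in $E$, so \emph{$u$ does not divide $p$}. The factor of $P_a$ at $u$ vanishes at $s=0$. By (\ref{product}) and (\ref{rational constant}), the $a$-th coefficient of $\CE(\phi)$ is a rational multiple of $\log N_u$, and so lies in $\CR_p$.

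Finally, put $L^*(s)=(d_Fd_{E/F})^{s/2}\Gamma_\BR(s+1)^gL(s)$, so that $L^*(1+s)=L^*(-s)$. The constant term of $E(z,s)$ is
$$\phi(0)(\RN y)^{s/2}+c'P_0(s)\frac{L^*(s)}{L^*(-s)}(\RN y)^{-s/2},\qquad c'=(-\pi i)^gc_f\frac{L(0)}{L(1)}.$$
The class number formula gives $L(0)\in\BQ^\times$, so $c'$ is rational and $c'P_0'(0)\in\CR_p$. By (\ref{SW coefficients}), $c'P_0(0)=-\phi(0)$. The derivative of the constant term is therefore
$$\phi(0)\left(\log\RN y-2\frac{(L^*)'(0)}{L^*(0)}\right)+c'P_0'(0).$$
Since $2\Gamma_\BR'(1)/\Gamma_\BR(1)=-\gamma_0-\log4\pi$, the expression in parentheses is $C(y)$. \qed

\section{The comparison}

In this section, we construct two forms of weight two whose non-holomorphic parts cancel. Their sum yields Theorem \ref{split}.

\subsection{A theta integral}

Fix $\sigma$, and put $v=v(\sigma)$. For $x\in V_\sigma$ and $l\in\BD_\sigma$, write $x=x_++x_-$ in $V_{\sigma,v}=l^\perp\oplus l$, and put $R(x,l)=-Q(x_-)\ge0$. In the coordinates of (\ref{disc metric}),
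$$R(x,l)=\frac{|\bar x_0w-\bar x_1|^2}{1-|w|^2}.$$
Put $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\mu=\frac i{2\pi}(1-|w|^2)^{-2}dw\wedge d\bar w$. Where $R\ne0$, we have
$$dd^c\log R=\mu,\qquad\frac i{2\pi}R\,\partial\log R\wedge\bar\partial\log R=Q(x_+)\,\mu.$$
By homogeneity, it is enough to check the second identity at $w=0$. Hence
\begin{equation}\label{Green equation}
dd^c\beta(4\pi y_vR)=(4\pi y_vQ(x_+)-1)e^{-4\pi y_vR}\,\mu.
\end{equation}

Define a $(1,1)$-form on $X_\sigma(\BC)$, depending on $z\in\CH^g$, by
$$\Theta_\sigma([l,k])=\sum_{x\in V_\sigma}\varphi(k^{-1}x)\,(4\pi y_vQ(x_+)-1)e^{-4\pi y_vR(x,l)}\,q^{Q(x)}\,\mu.$$
The factor of the general term at $v$ is
$$\left[(4\pi Q(x_+)-y_v^{-1})e^{2\pi iQ(x_+)z_v}\right]\cdot\left[y_ve^{2\pi iQ(x_-)\bar z_v}\right].$$
The first bracket is, up to sign, the image of the Gaussian of weight one under the raising operator $2i\partial/\partial z_v+y_v^{-1}$, so it has weight $3$. The second is the Gaussian of weight $-1$. At the other real places we have the Gaussian of weight two. So the theta series $\Theta_\sigma$ has weight two in $z$, for a congruence subgroup depending only on $\varphi$. Since $X_\sigma(\BC)$ is compact,
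$$I_\sigma(z)=\int_{X_\sigma(\BC)}\log|f_\sigma|^2\cdot\Theta_\sigma$$
is a form of weight two.

For admissible $m$, Kudla's Green function is
$$\Xi_{\sigma,m}([l,k])=\sum_{x\in V_\sigma,\ Q(x)=m}\varphi(k^{-1}x)\,\beta(4\pi y_vR(x,l)).$$
Locally, apart from finitely many terms, the sum converges with all its derivatives, because $\tr\,Q(x)+2R(x,l)$ is positive definite. Near any point $P$, the function $\Xi_{\sigma,m}+\ord_P(Z(m))\log|w|^2$ is smooth. By (\ref{Green equation}), $dd^c\,\Xi_{\sigma,m}$ is the $m$-th coefficient of $\Theta_\sigma$ away from $Z(m)$.

\begin{lem}\label{theta integral}
For admissible $m$, the $m$-th coefficient of $I_\sigma$ is
$$\Xi_{\sigma,m}^*(D)+2(\log|f_\sigma|)^*(Z(m)).$$
\end{lem}

\begin{proof}
Let $u_1,u_2$ have the singularities $-\ord_P(D_i)\log|w|^2$ along divisors $D_1,D_2$, and let $\omega_i$ be the smooth extension of $dd^cu_i$. Stokes' theorem on the complement of small discs $|w|\le\epsilon$ gives
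$$\int u_1\omega_2+u_2^*(D_1)=\int u_2\omega_1+u_1^*(D_2).$$
At a common point of $D_1$ and $D_2$, the two boundary terms in $\log\epsilon$ cancel. Now take $u_1=-\log|f_\sigma|^2$, for which $D_1=D$ and $\omega_1=0$, and take $u_2=\Xi_{\sigma,m}$.
\end{proof}

\subsection{A mixed series}

For $k$ in the support of $n$ and $x\in Ee$, let $\phi_{k,x}$ be the function $x'\mapsto\varphi(k^{-1}(x+x'))$ on $\BW$. Since $k_p\in\BT_pU_p$, it is either zero or satisfies the hypothesis of Proposition \ref{Eisenstein}. Define
$$I(z)=\sum_kn(k)\sum_{x\in Ee}q^{Q(x)}\,\CE(\phi_{k,x}).$$
Each function $\varphi(k^{-1}\,\cdot\,)$ is a finite sum of products of Schwartz functions on the two summands of $\BV$. So $I$ is a finite sum of products of a theta series of weight one and a series $\CE(\phi)$. It is therefore a form of weight two.

\begin{lem}\label{mixed}
For admissible $m$, the $m$-th coefficient of $I$ differs from
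$$2g\kappa_E\,b(m)-\frac g{[K:\BQ]}\sum_\sigma\Xi_{\sigma,m}^*(D)$$
by an element of $\CR_p$ independent of $y$.
\end{lem}

\begin{proof}
Insert the expansion of Proposition \ref{Eisenstein}. Its first term contributes $b(m)C(y)$. Its second term contributes a finite sum of constants in $\CR_p$. For $v=v(\sigma)$, the $v$-part of its third term contributes $-B_\sigma$, where
$$B_\sigma=\sum_kn(k)\sum_{x\in V_\sigma\setminus Ee,\ Q(x)=m}\varphi(k^{-1}x)\,\beta(4\pi y_vR(x,l_0)).$$
Here the average over $t$ in the definition of $r_v$ has been absorbed into the sum over $k$, because $n$ is invariant under $\BT$.

The sum $B_\sigma$ consists of the terms of $\Xi_{\sigma,m}^*(D)$ with $x\notin Ee$. For $x\in Ee$ with $Q(x)=m$, take coordinates centered at $l_0$. Then $R(x,l)=m_v|w|^2/(1-|w|^2)$. By (\ref{disc metric}), the regularized value of $\beta(4\pi y_vR)$ at $l_0$ is $-\gamma_0-\log(4\pi y_vm_v)$. Thus
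$$B_\sigma=\Xi_{\sigma,m}^*(D)+b(m)\big(\gamma_0+\log(4\pi y_v|m_v|)\big).$$
Summing over the real places $v$ is the same as applying $\frac g{[K:\BQ]}\sum_\sigma$. The total multiple of $b(m)$ is therefore
$$C(y)-\sum_v\big(\gamma_0+\log(4\pi y_v|m_v|)\big)=2g\kappa_E-\log(d_Fd_{E/F})-\log|\RN m|.$$
By (\ref{admissible}), this is $\equiv2g\kappa_E$.
\end{proof}

\subsection{Proof of Theorem \ref{split}}

We use the following classical fact; see \cite[\S9]{Sh}, or the $q$-expansion principle in \cite[\S6]{Ra}.

\begin{thm}\label{rationality}
Every holomorphic Hilbert modular form of parallel weight two for a congruence subgroup of $\SL_2(F)$ is a complex linear combination of such forms with rational Fourier coefficients.
\end{thm}

For a form $G$, let $G^\flat$ be the part of its Fourier expansion with admissible index. Then $G^\flat$ is a form of the same weight. Indeed, the indices of $G$ lie in a fractional ideal, on which admissibility is a congruence condition. So $G^\flat$ is a finite linear combination of translates $G(z+t)$ with $t\in F$.

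By (\ref{b}), the series $\theta=\sum_mb(m)q^m$ is a theta series of the totally definite binary space $Ee$. Hence $\theta^\flat$ has weight one. It is nonzero by Lemma \ref{nonzero}.

On the other hand, consider the form of weight two
$$\CG=\Big(I+\frac g{[K:\BQ]}\sum_\sigma I_\sigma\Big)^\flat.$$
The terms $\Xi^*_{\sigma,m}(D)$ in Lemmas \ref{theta integral} and \ref{mixed} cancel. So the coefficients $a(m)$ of $\CG$ do not depend on $y$, and $\CG$ is holomorphic. As $g\ge2$, it is a Hilbert modular form by Koecher's principle. By Proposition \ref{arithmetic side},
$$a(m)\equiv2g(\kappa_E-\kappa)\,b(m)\qquad\text{for all admissible }m.$$

Suppose that $\kappa\not\equiv\kappa_E$. Choose a $\BQ$-linear map $\pi_0:\BC\to\BQ$ which kills $\CR_p$ and sends $2g(\kappa_E-\kappa)$ to $1$. By Theorem \ref{rationality}, write $\CG=\sum_jt_j\CG_j$, where $t_j\in\BC$ and the $\CG_j$ have weight two and rational coefficients. Applying $\pi_0$ to each coefficient gives
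$$\theta^\flat=\sum_j\pi_0(t_j)\,\CG_j.$$
So $\theta^\flat$ has both weight one and weight two for some congruence subgroup. This forces $\theta^\flat=0$, a contradiction.

Hence $\kappa\equiv\kappa_E$. This proves Theorem \ref{split}, and with it Theorems \ref{nearby} and \ref{main}. \qed

\end{document}
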